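# Fractional Gaussian free field correlations in the long-range Ising model at every non-critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gunaratnam and Panis found fractional Gaussian free field correlations in the Ising model on $\mathbb Z^d$, $d\ge2$, with couplings $|x|^{-d-\alpha}$, at zero field and for $\beta<\beta_c$. We extend their theorem to every $(\beta,h)\neq(\beta_c,0)$, for all $\alpha>0$, all local observables and anisotropic couplings. The main step is the sharp asymptotic formula $\langle\sigma_0;\sigma_x\rangle\sim\beta\chi^2J_x$ at every non-critical point. For $h\ne0$ this proves a conjecture of Iagolnitzer and Souillard. In the ordered phase, even the upper bound $O(J_x)$ was previously known only at very low temperature.

## 1. Introduction

Let $d\ge2$ and $\alpha>0$. Let $J$ be an even function on $\mathbb Z^d$ with $J_0=0$ and
$$c|x|^{-d-\alpha}\le J_x\le C|x|^{-d-\alpha}\qquad(x\ne0).\tag{J}$$
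Consider the Ising model with Hamiltonian $-\sum_{\{x,y\}}J_{x-y}\sigma_x\sigma_y-h\sum_x\sigma_x$ at inverse temperature $\beta>0$. We take $h\ge0$ and write $\langle\cdot\rangle$ for the infinite-volume plus state. Negative fields and the minus state follow by a spin flip.

Let $m^*(\beta)$ be the spontaneous magnetisation and $\beta_c=\inf\{\beta:m^*(\beta)>0\}$. For a local function $F$, let $F_x$ be its translate by $x$. With $\langle\cdot\,;\cdot\rangle$ denoting covariance, put
$$G(x)=\langle\sigma_0;\sigma_x\rangle,\qquad \chi=\sum_xG(x),\qquad \chi_F=\sum_x\langle F;\sigma_x\rangle .$$

### Previous results

* **$h=0$, $\beta<\beta_c$.** Newman and Spohn [NS] proved that $G(x)$ is asymptotically proportional to $J_x$. Aoun [Ao] extended this to Potts models. For $J_x=\mathbf C|x|^{-d-\alpha}$, Gunaratnam and Panis [GP] deduced their main theorem: the Taylor-renormalised covariance of the smeared spin field, suitably rescaled, converges to a multiple of the covariance of a fractional Gaussian free field.
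* **$h\neq0$.** Iagolnitzer and Souillard [IS] proved $G(x)\ge cJ_x$ and conjectured that $G$ decays like $J$ for every $h\ne0$. They proved this for large $|h|$, and obtained a weaker exponent in general. We follow the account in [ABMRW].
* **$h=0$, $\beta>\beta_c$.** Affonso, Bissacot, Maia, Rodrigues and Welsch [ABMRW] proved $G(x)\le CJ_x$ for sufficiently large $\beta$, by a cluster expansion. Bissacot and Corsini [BC] treated low temperatures in $d=1$.

For short-range models, exponential decay of $G$ is known for all $\beta>\beta_c$ [DGR, GPPS]. Those results do not cover power-law couplings.

### New results

**Theorem 1.** *Assume (J) and $(\beta,h)\ne(\beta_c,0)$.*

*(a) $G(x)\le CJ_x$ for all $x\ne0$. In particular $\chi<\infty$.*

*(b) Suppose also that $J_{x+z}/J_x\to1$ as $|x|\to\infty$, for each $z$. Then for all local functions $F,H$,*
$$\langle F;H_x\rangle=\big(\beta\chi_F\chi_H+o(1)\big)J_x\qquad(|x|\to\infty).$$
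*In particular $G(x)\sim\beta\chi^2J_x$. If $J_x=\mathbf C|x|^{-d-\alpha}$, the $o(1)$ is $O(|x|^{-\min(\alpha,3)/4})$.*

By (a) and Newman's central limit theorem [N], the centred spin field scales to white noise at every non-critical point. The next theorem identifies the fractional correction to its covariance.

Let $p$ be the largest even integer strictly below $\alpha$. Let $\mathrm{Tay}_pg(\cdot\,;a)$ be the Taylor polynomial of degree $p$ of $g$ at $a$. For a local function $F$ and real $f,g\in C_c^\infty(\mathbb R^d)$, set
$$R_L^F(f,g)=L^{-d}\sum_{x,y}f(x/L)\big[g(y/L)-\mathrm{Tay}_pg(y/L;x/L)\big]\langle F_x;F_y\rangle .$$
Define
$$(N_L,\kappa_\alpha)=\begin{cases}\Big(L^\alpha,\ -\dfrac{\pi}{2\Gamma(1+\alpha)\sin(\pi\alpha/2)}\Big),&\alpha\notin2\mathbb N,\\[3mm] \Big(\dfrac{L^\alpha}{\log L},\ \dfrac{(-1)^{\alpha/2}}{\alpha!}\Big),&\alpha\in2\mathbb N.\end{cases}$$

**Theorem 2.** *Assume (J) and $J_x\sim A(x/|x|)|x|^{-d-\alpha}$, where $A$ is continuous and positive on the unit sphere. Let $\psi(k)=\int_{S^{d-1}}|k\cdot\omega|^\alpha A(\omega)\,d\omega$. For every $(\beta,h)\ne(\beta_c,0)$ and every local $F$,*
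$$\lim_{L\to\infty}N_LR^F_L(f,g)=\beta\chi_F^2\,\kappa_\alpha\int_{\mathbb R^d}\psi(k)\,\overline{\hat f(k)}\,\hat g(k)\,\frac{dk}{(2\pi)^d}.$$

If $A$ is constant, the integral is a positive multiple of $\int f\,(-\Delta)^{\alpha/2}g$. This is the covariance of the fractional Gaussian free field with Hurst parameter $-(d+\alpha)/2$.

The main theorem of [GP] is the case $h=0$, $\beta<\beta_c$, $F=\sigma_0$, $J_x=\mathbf C|x|^{-d-\alpha}$. Their normalisation divides $R_L^F$ by $\chi+o(1)$. Their constants also contain a factor $1/2$, apparently inherited from the Potts normalisation of $\beta$, which is absent for the Hamiltonian above.

For general $A$ the integral is still a covariance, since $\psi\ge0$. This answers the question raised in [GP, Remark 3.1].

### Method and credits

The main work concerns the ordered phase. We express $G$ as a sum over odd components of a random current that avoid the ghost cluster. Components with $n$ vertices have total weight at most $n^CJ_x$, and they avoid the ghost cluster with probability at most $Ce^{-n^{1/4}}$. The second bound comes from comparing two Ising layers coupled with opposite signs.

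Several ingredients come from earlier work.

* Integrating Lebowitz's inequality [L77] in $\beta$ is due to Lebowitz and Pfister [LP].
* Weak boundary fields, handled by Lee–Yang analyticity, appear in [FP, B].
* Our coarse graining is of Pisztora's type [P].
* The coupling of double currents with the XOR-Ising model is known; see [HJK]. We use it for two different graphs.
* That a single long edge dominates is the mechanism in [NS, Ao].

## 2. Preliminaries

We use the Griffiths and FKG inequalities, the Lee–Yang theorem, and basic properties of FK percolation and random currents. We also use two theorems valid under (J).

* The function $m^*$ is continuous on $(\beta_c,\infty)$ (Raoufi [R]).
* If $h=0$ and $\beta<\beta_c$, then $\chi<\infty$ (Aizenman, Barsky and Fernández [ABF]).

In Sections 2–5, lengths and distances are in the sup norm $\|\cdot\|$. We write $\Lambda_r(x)$ for the ball of radius $r$, and $\Lambda_r=\Lambda_r(0)$. Constants may depend on $d,J,\beta,h$ and on the observables, but never on the volume $\Lambda$.

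For finite sets $U\subset\Lambda\subset\mathbb Z^d$, let $\mathbb G^U$ be the complete graph on $(\Lambda\setminus U)\cup\{\mathfrak g\}$, with couplings
$$K_{xy}=\beta J_{x-y},\qquad K_{x\mathfrak g}=\beta h+\beta\sum_{y\notin\Lambda}J_{x-y}.$$
The ghost spin is $\sigma_{\mathfrak g}=1$, and sites outside $\Lambda$ are identified with $\mathfrak g$. The Ising measure on $\mathbb G^U$ is denoted $\langle\cdot\rangle^U_\Lambda$. It is the plus measure in $\Lambda$ with the sites of $U$ deleted. We omit $U$ when it is empty, and write $\sigma_A=\prod_{x\in A}\sigma_x$.

**Lemma 3.** *Consider two Ising measures on a finite graph with a ghost, with couplings $K$ and $K'$ such that $|K'_e|\le K_e$ for all edges. Put $\Delta(x,y)=\langle\sigma_x\sigma_y\rangle_K-\langle\sigma_x\sigma_y\rangle_{K'}$. Then $\Delta\ge0$. If $x_0,\dots,x_k$ are vertices, possibly the ghost, with $\langle\sigma_{x_i}\rangle_K\ge\mu>0$, then*
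$$\Delta(x_0,x_k)\le\mu^{-4}\sum_{i=1}^k\Delta(x_{i-1},x_i).$$

*Proof.* Sample $\sigma,\sigma'$ independently from the two measures and put $\epsilon=\sigma\sigma'$. Given $\epsilon$, the field $\sigma$ has nonnegative couplings $K_{xy}+K'_{xy}\epsilon_x\epsilon_y$. By Griffiths' first inequality,
$$(\sigma_A-\sigma'_A)(1\pm\sigma_B\sigma_B')=\sigma_A(1-\epsilon_A)(1\pm\epsilon_B)$$
has nonnegative mean. This gives Lebowitz's inequality
$$\langle\sigma_A\rangle_K-\langle\sigma_A\rangle_{K'}\ge\big|\langle\sigma_A\sigma_B\rangle_K\langle\sigma_B\rangle_{K'}-\langle\sigma_B\rangle_K\langle\sigma_A\sigma_B\rangle_{K'}\big| .$$
Let $\varphi_i=\langle\sigma_{x_0}\sigma_{x_i}\rangle_{K'}/\langle\sigma_{x_0}\sigma_{x_i}\rangle_K$. The denominators are at least $\mu^2$. Taking $\sigma_A=\sigma_{x_{i-1}}\sigma_{x_i}$ and $\sigma_B=\sigma_{x_0}\sigma_{x_{i-1}}$ gives $|\varphi_i-\varphi_{i-1}|\le\mu^{-4}\Delta(x_{i-1},x_i)$. Finally, $\varphi_0=1$ and $\Delta(x_0,x_k)\le1-\varphi_k$. ∎

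## 3. Magnetisation near a deleted set

In this section $h=0$, the inverse temperature is $b>\beta_c$, and $\theta=m^*(b)$. Let $Q$ be a cube of side $L=2^k$. Let $3Q$ and $5Q$ be the concentric cubes of sides $3L$ and $5L$.

### 3.1. Long-range order with free boundary conditions

**Lemma 4.** *For the free measure on $3Q$,*
$$\liminf_{L\to\infty}|Q|^{-2}\sum_{x,y\in Q}\langle\sigma_x\sigma_y\rangle^{\rm free}_{3Q}\ge\theta^2 .$$

*Proof.* Fix $b'\in(\beta_c,b)$ and put $w_x=\sum_{y\notin3Q}J_{x-y}>0$. Let $\nu_{s,\lambda}$ be the Ising measure on $3Q$ with couplings $sJ$ and field term $\lambda\sum_xw_x\sigma_x$. Let $Z_{s,\lambda}$ be its partition function.

*Step 1: a weak boundary field selects the plus phase.* We claim that for each $\lambda>0$,
$$\min_{x\in Q}\nu_{b',\lambda}(\sigma_x)\to m^*(b').\tag{1}$$
Take any sequence $x_L\in Q$ and put $M_L(\lambda)=\nu_{b',\lambda}(\sigma_{x_L})$.

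For real $\lambda\ge b'$, Griffiths' inequality gives $M_L(\lambda)\ge m^*(b')$. For fixed $r$, the weights $w$ tend to zero uniformly on $\Lambda_r(x_L)$. Fixing all spins outside this ball to $+1$, then letting $L\to\infty$ and $r\to\infty$, gives $\limsup M_L(\lambda)\le m^*(b')$. So $M_L\to m^*(b')$ on $[b',\infty)$.

By the Lee–Yang theorem, $M_L$ is analytic on $\{\operatorname{Re}\lambda>0\}$. The same theorem, with an extra field $z$ at $x_L$, gives $\cosh z+M_L\sinh z\ne0$ whenever $\operatorname{Re}z>0$. The function $\coth$ maps the right half-plane onto that half-plane minus $\{1\}$. Hence $|M_L+2|\ge1$. Vitali's theorem applied to $1/(M_L+2)$ proves (1).

*Step 2: an energy bound.* Put $S_L=\sum_{j=0}^k2^{j(1-\alpha)}$. By (J),
$$0\le\log\frac{Z_{s,\lambda}}{Z_{s,0}}\le\lambda\sum_{x\in 3Q}w_x\le C\lambda L^{d-1}\sum_zJ_z\min(\|z\|,L)\le C\lambda L^{d-1}S_L .$$
The $s$-derivative of the logarithm is $\sum_{\{x,y\}}J_{x-y}\Delta_s(x,y)$, where
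$$\Delta_s(x,y)=\nu_{s,\lambda}(\sigma_x\sigma_y)-\nu_{s,0}(\sigma_x\sigma_y)\ge0.$$
So for some $s\in[b',b]$,
$$\sum_{x,y\in Q}J_{x-y}\Delta_s(x,y)\le C\lambda L^{d-1}S_L .\tag{2}$$
Here and below, $C$ may depend on $b,b'$ but not on $\lambda$ or $L$.

*Step 3: chaining at every scale.* By (1), for large $L$ Lemma 3 applies to $\Delta_s$ and to points of $Q$, with $\mu=m^*(b')/2$. Let $\bar\Delta$ be the average of $\Delta_s$ over $Q\times Q$.

Fix $r=2^j\le L$ and divide $Q$ into subcubes of side $r$. Choose $x,y\in Q$ independently and uniformly. Join their subcubes by the path that corrects one coordinate after another, and choose an independent uniform point in each intermediate subcube. This gives a chain of points from $x$ to $y$.

Any given pair of equal or adjacent subcubes occurs consecutively in this chain with probability at most $(L/r)^{1-d}$. Given the subcubes, the points are independent and uniform. Averaging Lemma 3 yields
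$$\bar\Delta\le C(L/r)^{1-d}\,r^{-2d}\sum_{x,y\in Q,\ \|x-y\|<2r}\Delta_s(x,y).$$
Multiply by $r^{1-\alpha}$ and sum over $j$. For $x\ne y$, the sum of $r^{-d-\alpha}$ over dyadic $r>\|x-y\|/2$ is at most $CJ_{x-y}$. Therefore (2) gives
$$S_L\bar\Delta\le CL^{1-d}\sum_{x,y\in Q}J_{x-y}\Delta_s(x,y)\le C\lambda S_L .$$

By Griffiths' inequalities,
$$\nu_{b,0}(\sigma_x\sigma_y)\ge\nu_{s,0}(\sigma_x\sigma_y)\ge\nu_{b',\lambda}(\sigma_x)\nu_{b',\lambda}(\sigma_y)-\Delta_s(x,y).$$
So the lower limit in the lemma is at least $m^*(b')^2-C\lambda$. Let $\lambda\downarrow0$, then $b'\uparrow b$, and use the continuity of $m^*$. ∎

### 3.2. Coarse graining

For finite $D$, let $\phi^0_D$ be the free FK-Ising measure on the edges inside $D$. Let $\phi_D^1$ be the FK-Ising measure on the edges meeting $D$, with $D^c$ wired.

We use the following standard comparison. In an FK-Ising measure on a graph containing all edges inside $D$, condition on the edges with no endpoint in $D$. The conditional law of the remaining edges lies stochastically between $\phi_D^0$ and $\phi^1_D$. Absent edges count as closed.

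For $A\subset3Q$, let $Y_A$ be the number of points of $A$ lying in clusters of $\omega|_{5Q}$ with at least $L$ vertices. Let $X$ be the largest number of points of $Q$ in a single cluster of $\omega|_{3Q}$.

**Lemma 5.** *As $L\to\infty$:*

*(a) for each $\varepsilon>0$, $\phi^1_{5Q}(Y_A>(\theta+\varepsilon)|A|)\to0$, uniformly in $Q\subset A\subset3Q$;*

*(b) $X/|Q|\to\theta$ in probability under $\phi^0_{3Q}$.*

*Proof.* (a) Fix $r$ and $j$. For large $L$, every point $x$ counted by $Y_A$ is connected to $\Lambda_r(x)^c$. Take $x_1,\dots,x_j\in A$ at mutual distances at least $\sqrt L$, and dominate by $\phi^1_D$ with $D=\bigcup_i\Lambda_r(x_i)$. The total coupling between different balls tends to zero. So all $j$ points are counted with probability at most $\langle\sigma_0\rangle_{\Lambda_r}^j+o(1)$.

The other $j$-tuples form a vanishing fraction of $A^j$. Letting $r\to\infty$ gives $\limsup\phi^1_{5Q}[(Y_A/|A|)^j]\le\theta^j$. Apply Markov's inequality and let $j\to\infty$.

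(b) By domination, (a) also holds under $\phi^0_{3Q}$. Lemma 4 and (a) give
$$(\theta^2-o(1))|Q|^2\le\sum_{x,y\in Q}\phi^0_{3Q}(x\leftrightarrow y)\le\phi^0_{3Q}[XY_Q]+L|Q|\le\theta|Q|\,\phi^0_{3Q}[X]+o(|Q|^2).$$
Thus $X/|Q|$ has mean at least $\theta-o(1)$. Since $X\le\max(Y_Q,L)$, it exceeds $\theta+\varepsilon$ with vanishing probability. Together these prove (b). ∎

A *ray* from $v$ is a set $\{v+je:j\ge0\}$, where $e$ is a coordinate unit vector. Put $\ell_n=\lceil(\log n)^2\rceil$.

**Proposition 6.** *For every $\varepsilon>0$ there is $n_0$ with the following property. Let $n\ge n_0$ and $U\subset\Lambda$ with $|U|\le n$. If some ray from $v$ is at distance greater than $\ell_n$ from $U$, then $\langle\sigma_v\rangle^U_\Lambda\ge\theta-\varepsilon$.*

*Proof.* Let $\phi$ be the decreasing limit, as $\Lambda\uparrow\mathbb Z^d$, of the wired FK measures with $U$ deleted. Then $\langle\sigma_v\rangle_\Lambda^U\ge\phi(v\leftrightarrow\infty)$.

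Call a cluster of $\omega|_{3Q}$ a *giant* of $Q$ if it contains at least $0.9\theta|Q|$ points of $Q$. By Lemma 5(b), some point of $Q$ belongs to a giant with $\phi^0_{3Q}$-probability at least $\theta-o(1)$. Translate $Q$ so that this point is $v$.

For $z\in\mathbb Z^d$, put $Q_z=Q+Lz/2$. Call $z$ *blocked* if $5Q_z$ meets $U$. There are at most $10^dn$ blocked sites. Call an unblocked site $z$ *good* if both of the following hold, and *bad* otherwise.

1. $Q_z$ has a giant.
2. For each nearest neighbour $z'$ of $z$, fewer than $1.8\theta|Q|$ points of $Q_z\cup Q_{z'}$ lie in clusters of $\omega|_{5Q_z}$ with at least $L$ vertices.

For large $L$, giants have at least $L$ vertices. Since $3Q_{z'}\subset5Q_z$, condition 2 forces giants at neighbouring good sites to intersect. So if an infinite nearest-neighbour path of good sites starts at $0$, every giant of $Q$ is connected to infinity.

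We have $|Q_z\cup Q_{z'}|=1.5|Q|$. By Lemma 5, the probability that $z$ is bad, given the edges not meeting $5Q_z$, therefore tends to zero uniformly as $L\to\infty$. Sites in one residue class modulo $10$ have disjoint boxes $5Q_z$. Hence, for every finite $T$,
$$\phi(\text{all sites of }T\text{ are bad})\le\delta^{|T|},\qquad\delta=\delta(L)\to0.\tag{3}$$

Let $e$ be the direction of the ray. Every blocked site is at distance at least $2\ell_n/L-6$ from $\{je:j\ge0\}$. For fixed $L$ and large $n$, this exceeds $\ell_n/L+2$. In particular $0$ is unblocked.

Suppose that $0$ is good and its good cluster is finite. The outer vertex boundary $B$ of this cluster is $*$-connected, that is, connected by steps of sup-length one [T]. It consists of bad or blocked sites, and it meets both $\mathbb Ne$ and $-\mathbb Ne$. There are two cases.

* $B$ has no blocked site. Then it is a $*$-connected set of bad sites containing a point $je$ with $0\le j\le|B|$.
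* $B$ has a blocked site. Then it contains a self-avoiding $*$-path of at least $\ell_n/L$ bad sites that starts next to a blocked site.

By (3) and a union bound, the probability that no infinite good path starts at $0$ is at most
$$\sum_{j\ge1}j(C\delta)^j+Cn(C\delta)^{\ell_n/L},$$
with $C=C(d)$. This is arbitrarily small if we choose first $L$ and then $n_0$ large. Since $v$ belongs to a giant of $Q$ with $\phi$-probability at least $\theta-o(1)$, the proposition follows. ∎

## 4. Two estimates for random currents

In this section, either $h>0$, or $h=0$ and $\beta>\beta_c$.

For a set of edges $\eta$, let $\partial\eta$ be its set of odd-degree vertices other than $\mathfrak g$. Put $t_e=\tanh K_e$ and $t^\eta=\prod_{e\in\eta}t_e$. Define
$$Z^U(A)=\sum_{\eta\subset\mathbb G^U,\ \partial\eta=A}t^\eta,\qquad Z^U=Z^U(\emptyset).$$
Then $\langle\sigma_A\rangle^U_\Lambda=Z^U(A)/Z^U$.

A current $\mathbf n$ assigns a nonnegative integer to each edge and has weight $w(\mathbf n)=\prod_eK_e^{\mathbf n_e}/\mathbf n_e!$. Its source set is $\partial\eta$, where $\eta$ is its set of odd edges. Under the normalised measure with prescribed sources, $\eta$ has law proportional to $t^\eta$. Given $\eta$, the values $\mathbf n_e$ are independent, and $\mathbf n_e=0$ with probability $1/\cosh K_e$ for $e\notin\eta$.

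Fix distinct $x,y\in\Lambda$. Let $\mathbf n_1,\mathbf n_2$ be independent currents on $\mathbb G$ with source sets $\{x,y\}$ and $\emptyset$. The switching lemma (see [ADS]) gives
$$\langle\sigma_x;\sigma_y\rangle_\Lambda=\langle\sigma_x\sigma_y\rangle_\Lambda\,\mathbf P(x\not\leftrightarrow\mathfrak g\text{ in }\mathbf n_1+\mathbf n_2).\tag{4}$$
On this event, the component $\gamma$ of $x$ in the odd edges of $\mathbf n_1$ avoids $\mathfrak g$. By parity, $\partial\gamma=\{x,y\}$. Let $V(\gamma)$ be its vertex set, and let $q(\gamma)$ be the conditional probability of $x\not\leftrightarrow\mathfrak g$ given $\gamma$. Then
$$\langle\sigma_x;\sigma_y\rangle_\Lambda=\sum_\gamma\rho(\gamma)q(\gamma),\qquad\rho(\gamma)=t^\gamma\,\frac{Z^{V(\gamma)}}{Z^\emptyset}.\tag{5}$$
The sum is over connected graphs in $\Lambda$ with $\partial\gamma=\{x,y\}$.

### 4.1. Large components meet the ghost cluster

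**Proposition 7.** *If $|V(\gamma)|=n$, then $q(\gamma)\le Ce^{-n^{1/4}}$.*

*Proof.* We may assume that $n$ is large. Put $U=V(\gamma)$ and $\ell=\ell_n$.

Given $\gamma$, the restriction of $\mathbf n_1$ to $\mathbb G^U$ is a sourceless current on that graph. It is independent of $\mathbf n_2$ and of the values of $\mathbf n_1$ on the edges leaving $U$, which are even. Let $\mathcal C$ be the cluster of $\mathfrak g$ in $(\mathbf n_1+\mathbf n_2)|_{\mathbb G^U}$. If $x\not\leftrightarrow\mathfrak g$, then $\mathbf n_1$ vanishes on all edges from $U$ to $\mathcal C$. Writing $\mathbf E$ for expectation given $\gamma$, we get
$$q(\gamma)\le\mathbf E\prod_{u\in U,\ v\in\mathcal C}(\cosh K_{uv})^{-1}.\tag{6}$$

If $h>0$, the factors with $v=\mathfrak g$ give $q(\gamma)\le(\cosh\beta h)^{-n}$. So assume $h=0$, and put $m=m^*(\beta)>0$.

If at least $n^{1/3}$ points of $U$ lie within distance $2\ell+1$ of $\Lambda^c$, the same factors give $q(\gamma)\le\exp(-cn^{1/3}\ell^{-2d-2\alpha})$, which suffices. Assume there are fewer such points.

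*Step 1: disjoint magnetised rays.* By the Loomis–Whitney inequality, at least $n^{1-1/d}\ge\sqrt n$ lines in some coordinate direction $e$ meet $U$. On each such line, take the point $v$ just after the last point within distance $\ell$ of $U$. Then $\operatorname{dist}(v,U)=\ell+1$, and the ray from $v$ in direction $e$ stays at distance greater than $\ell$ from $U$.

Discard those $v$ within distance $\ell$ of $\Lambda^c$. There are at most $n^{1/3}(2\ell+3)^d$ of them. The remaining points form a set $S\subset\Lambda\setminus U$ with $|S|\ge\sqrt n/2$.

By continuity of $m^*$, fix $\beta'\in(\beta_c,\beta)$ with $m^*(\beta')>\mu:=0.9m$. By Proposition 6, every point of these rays has magnetisation at least $\mu$ on $\mathbb G^U$ at inverse temperature $\beta'$.

Put
$$a=\min_{0<\|z\|\le\ell+1}\log\cosh(\beta J_z)\asymp\ell^{-2d-2\alpha}.$$
Then (6) gives $q(\gamma)\le\mathbf E\,e^{-a|S\cap\mathcal C|}$.

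*Step 2: two Ising layers.* Give $\mathcal C$ the sign $+$, and give the other clusters of $(\mathbf n_1+\mathbf n_2)|_{\mathbb G^U}$ independent fair signs. Call the resulting field $\tau$. For $A\subset\Lambda\setminus U$, let $\mathcal F_A$ be the event that every cluster other than $\mathcal C$ contains an even number of points of $A$. Then
$$\mathbf E[\tau_A]=\mathbf E[\mathbf 1_{\mathcal F_A}]=\langle\sigma_A\rangle^U_\Lambda\,\langle\sigma_A\rangle_\Lambda .$$
The second equality is the switching lemma for nested graphs. Indeed, view the total current as a multigraph and count its sub-multigraphs lying in $\mathbb G^U$. On $\mathcal F_A$, those with sources $A$ and those without sources are equal in number. Off $\mathcal F_A$, there are none with sources $A$.

Thus $\tau$ has the law of $\sigma\sigma'$, where $\sigma$ and $\sigma'$ are independent Ising fields on $\mathbb G^U$ and $\mathbb G$. Given the clusters, $\sum_{v\in S}\tau_v$ has mean $|S\cap\mathcal C|$. By Jensen's inequality,
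$$q(\gamma)\le\mathbf E\,e^{-a\sum_{v\in S}\tau_v}=\frac{W_-(\beta,a)}{W_+(\beta,0)}.\tag{7}$$
Here $W_\pm(b,s)$ is the partition function of the two layers at inverse temperature $b$, with the extra weight $\exp(\pm s\sum_{v\in S}\sigma_v\sigma'_v)$. Let $\langle\cdot\rangle_\pm$ be the corresponding measures.

*Step 3: comparing the two signs.* Put $\Phi=\log(W_+/W_-)$, and let $b\in[\beta',\beta]$ and $s\ge0$. Lemma 3 applies to $\langle\cdot\rangle_+$ and $\langle\cdot\rangle_-$, with a common ghost for the two layers. In its notation,
$$\partial_b\Phi=\sum_{\{u,u'\}}(K_{uu'}/\beta)\,\Delta(u,u'),$$
where the sum runs over the edges of both layers. All terms are nonnegative.

For $v\in S$, follow its ray in the first layer until it leaves $\Lambda$, that is, until it reaches $\mathfrak g$. Return along the same ray in the second layer. By Griffiths' inequality, all vertices of this path have $\langle\cdot\rangle_+$-magnetisation at least $\mu$. All its edges have $K_{uu'}/\beta\ge J_e$. The paths for different $v$ are edge-disjoint. Hence Lemma 3 gives
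$$\sum_{v\in S}\big(\langle\sigma_v\sigma'_v\rangle_+-\langle\sigma_v\sigma'_v\rangle_-\big)\le C_0\,\partial_b\Phi,\qquad C_0=\mu^{-4}/J_e .$$
On the other hand, $\partial_s\Phi=\sum_{v\in S}(\langle\sigma_v\sigma'_v\rangle_++\langle\sigma_v\sigma'_v\rangle_-)$. Adding the two relations,
$$\partial_s\Phi+C_0\,\partial_b\Phi\ge2\sum_{v\in S}\langle\sigma_v\sigma'_v\rangle_+\ge2\mu^2|S| .$$
For large $n$ we have $C_0a\le\beta-\beta'$. Integrate along $b=\beta-C_0(a-s)$ for $0\le s\le a$. Since $\Phi(b,0)=0$,
$$\Phi(\beta,a)\ge1.62\,m^2a|S| .\tag{8}$$

*Step 4: the cost of the positive coupling.* An interlayer edge of strength $s\le a$ is equivalent to two edges in series of strength $s'$, where $\tanh^2s'=\tanh s$. Fixing the middle spins to $+1$ increases correlations. It also decouples the layers, leaving a field $s'$ on $S$ in each.

Fix $r_0$ such that $\langle\sigma_0\rangle_{\Lambda_{r_0}}<1.1m$ at inverse temperature $\beta$. For large $n$, we have $\Lambda_{r_0}(v)\subset\Lambda\setminus U$ for all $v\in S$, and $s'$ is uniformly small. Each decoupled layer then has magnetisation at most $1.1m$ at $v$. So $\langle\sigma_v\sigma'_v\rangle_+\le1.21m^2$, and integrating in $s$ gives
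$$\log\frac{W_+(\beta,a)}{W_+(\beta,0)}\le1.21\,m^2a|S| .\tag{9}$$

Combining (7)–(9),
$$q(\gamma)\le e^{-0.41m^2a|S|}\le\exp\big(-c\sqrt n\,\ell^{-2d-2\alpha}\big),$$
which proves the proposition. ∎

### 4.2. Components of a given size have polynomial weight

**Lemma 8.** *Let $n\ge2$, let $U\subset\Lambda$ with $|U|\le n$, and let $o\in\Lambda\setminus U$. Then*
$$\sum_\xi t^\xi\,\frac{Z^{U\cup V(\xi)}}{Z^U}\le n^C .$$
*The sum is over connected graphs $\xi$, possibly a single vertex, with $o\in V(\xi)\subset\Lambda\setminus U$, $|V(\xi)|\le n$ and $|\partial\xi|\le6$.*

*Proof.* We complete $\xi$ to a sourceless graph, at polynomial cost and with polynomial multiplicity. Put $U'=U\cup V(\xi)$.

For each $u\in\partial\xi$ there is a vertex $u^*$ of $\mathbb G^{U'}$ with
$$t_{uu^*}\ge n^{-C},\qquad\langle\sigma_{u^*}\rangle^{U'}_\Lambda\ge c .$$
If $h>0$, take $u^*=\mathfrak g$. If $h=0$, use Proposition 6 with $\varepsilon=m^*(\beta)/2$, and put $n'=\max(2n,n_0)$. Within distance $n'(2\ell_{n'}+1)$ of $u$, there is a point whose second coordinate differs by more than $\ell_{n'}$ from that of every point of $U'$. Its ray in the first coordinate direction satisfies the hypothesis of Proposition 6. Take this point as $u^*$, identifying it with $\mathfrak g$ if it lies outside $\Lambda$.

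Define $A$ by $\sigma_A=\prod_{u\in\partial\xi}\sigma_{u^*}$. By Griffiths' inequality, $Z^{U'}(A)\ge c^6Z^{U'}$. For each $\zeta\subset\mathbb G^{U'}$ with $\partial\zeta=A$, the graph
$$\eta=\xi\cup\{uu^*:u\in\partial\xi\}\cup\zeta$$
is a sourceless subgraph of $\mathbb G^U$. Moreover $t^\xi Z^{U'}\le n^C\sum_\zeta t^\eta$.

The pair $(\xi,\zeta)$ is determined by $\eta$ and the set $V=V(\xi)$. This set contains $o$, is connected in $\eta$, has at most $n$ vertices, and has at most six edges of $\eta$ leaving it.

Let $M_j$ be the largest possible number of such sets in any graph, with six replaced by $j$. Then $M_0\le1$. For $j\ge1$, fix a tree in the graph that contains $o$ and either has $n+1$ vertices or spans a smaller component of $o$. Unless $V$ is the whole component, one of the at most $n$ tree edges leaves $V$. Deleting that edge shows $M_j\le1+nM_{j-1}$. So $M_6\le(n+1)^6$.

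Summing over $\xi$ now gives $\sum_\xi t^\xi Z^{U\cup V(\xi)}\le n^C(n+1)^6Z^U$. ∎

## 5. Proof of Theorem 1

For a finite set $E$ of pairs of lattice sites, put $K(E)=\sum_{e\in E}K_e$. Let $\langle\cdot\rangle^{-E}$ be the plus state with these couplings removed.

**Proposition 9.** *Let $(\beta,h)\ne(\beta_c,0)$ and $x\ne y$.*

*(i) $\langle\sigma_x;\sigma_y\rangle\le CJ_{x-y}$.*

*(ii) Let $1\le r\le\|x-y\|$. If $K(E)\le1$ and $E$ contains all edges between $\Lambda_r(x)$ and $\Lambda_r(y)$, then*
$$\langle\sigma_x;\sigma_y\rangle^{-E}\le Cr^{-\alpha}J_{x-y}.$$

*Proof.* **Case 1: $h>0$ or $\beta>\beta_c$.** We prove bounds uniform in $\Lambda$ and then let $\Lambda\uparrow\mathbb Z^d$.

(i) Consider $\gamma$ in (5) with $n$ vertices, and choose a self-avoiding path from $x$ to $y$ in it. This path has an edge $e_1$ of length at least $\|x-y\|/n$, so
$$t_{e_1}\le Cn^{d+\alpha}J_{x-y}.$$
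Deleting $e_1$ leaves the component $\xi_1$ of $x$ and possibly a separate component $\xi_2$ of $y$. Each has at most four odd vertices. With $U_0=\emptyset$ and $U_j=U_{j-1}\cup V(\xi_j)$,
$$\rho(\gamma)=t_{e_1}\prod_jt^{\xi_j}\frac{Z^{U_j}}{Z^{U_{j-1}}}.\tag{10}$$
Given the components, there are at most $n^2$ choices of $e_1$. Sum over $\xi_2$ and then over $\xi_1$ using Lemma 8. This gives
$$\sum_{|V(\gamma)|=n}\rho(\gamma)\le n^CJ_{x-y}.$$
Now (5) and Proposition 7 prove (i).

(ii) The right side of (4) is a sum of $w(\mathbf n_1)w(\mathbf n_2)$ divided by the square of the sourceless current partition function. Removing $E$ restricts the sum to currents vanishing on $E$. It lowers the partition function by a factor of at most $e^{K(E)}$. Hence
$$\langle\sigma_x;\sigma_y\rangle^{-E}_\Lambda\le e^2\sum_{\gamma:\,\gamma\cap E=\emptyset}\rho(\gamma)q(\gamma),\tag{11}$$
where $\rho$ and $q$ refer to the original couplings.

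Choose the path and $e_1$ as before. Since $e_1\notin E$, either it starts outside $\Lambda_r(x)$ or it ends outside $\Lambda_r(y)$. So the path has another edge $e_2$ of length at least $r/n$.

Deleting $e_1$ and $e_2$ cuts the path into three segments. Every resulting component of $\gamma$ contains one of these segments and has at most six odd vertices. The edge $e_2$ has an endpoint in the component of $x$ or of $y$. If there is a component containing neither $x$ nor $y$, it contains the other endpoint of $e_2$.

Formula (10) holds for these components with an extra factor $t_{e_2}$. Sum in the following order, from the inside out, skipping absent components.

1. The edge $e_1$ contributes at most $n^CJ_{x-y}$.
2. The component containing neither $x$ nor $y$ contributes at most $n^C$, by Lemma 8.
3. The edge $e_2$ contributes at most $n\sum_{\|z\|\ge r/n}\beta J_z\le n^Cr^{-\alpha}$.
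4. The components of $y$ and of $x$ each contribute at most $n^C$, by Lemma 8.

So the graphs with $n$ vertices in (11) have total $\rho$-weight at most $n^Cr^{-\alpha}J_{x-y}$. Proposition 7 proves (ii).

**Case 2: $h=0$ and $\beta<\beta_c$.** Here the plus and free states agree, also after removing $E$, and $\chi<\infty$. Choose $R$ such that $D(z)=\beta J_z\mathbf 1_{\|z\|>R}$ satisfies $\chi\sum_zD(z)\le1/2$. Let $G_R$ be the two-point function with the couplings longer than $R$ removed. Its sum is at most $\chi$, so it decays exponentially by Simon's inequality [S].

Let $D'$ be the matrix $D(u-v)$ with the entries in $E$ set to zero. For (i), take $E=\emptyset$. In a finite free volume, add the couplings $sD'$ to the truncated model, and let $\mathsf G_s$ be the two-point matrix. Lebowitz's four-point inequality [L74] gives $\partial_s\mathsf G_s\le\mathsf G_sD'\mathsf G_s$ entrywise.

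The series $\sum_ks^k\mathsf G_0(D'\mathsf G_0)^k$ solves the corresponding differential equation. All matrices are nonnegative, so by Gronwall's lemma it dominates $\mathsf G_s$. Using Griffiths' inequality and passing to infinite volume,
$$\langle\sigma_x\sigma_y\rangle^{-E}\le\sum_{k\ge0}G_R(D'G_R)^k(x,y).$$

The $k$th term is a sum over walks from $x$ to $y$ with $N=2k+1$ steps. Some step has length at least $\|x-y\|/N$, hence weight at most $CN^{d+\alpha}J_{x-y}$. Summing over the other steps bounds the term by $C2^{-k}N^CJ_{x-y}$. This proves (i).

In (ii) we gain a further factor $CN^\alpha r^{-\alpha}$. If the long step is a $G_R$-step, it comes from exponential decay. If the long step is a $D'$-step, another step has length at least $r/N$, and it comes from summing over that step. ∎

Part (i) is Theorem 1(a).

*Proof of Theorem 1(b).* For a local function $F$, the two functions $\|F\|_\infty\sum_{u\in\operatorname{supp}F}\sigma_u\pm F$ are increasing. The FKG inequality therefore gives the standard bound (compare [N])
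$$|\langle F;H\rangle|\le\|F\|_\infty\|H\|_\infty\sum_{u\in\operatorname{supp}F,\ v\in\operatorname{supp}H}\langle\sigma_u;\sigma_v\rangle .\tag{12}$$
The same holds for $\langle\cdot\rangle^{-E}$. In particular $|\langle F;\sigma_u\rangle|\le C(1+|u|)^{-d-\alpha}$, so the sum defining $\chi_F$ converges absolutely.

Let $|x|$ be large and $r=\lfloor|x|^{1/4}\rfloor$. Let $E$ be the set of edges between $\Lambda_r$ and $\Lambda_r(x)$. Then $K(E)\le Cr^{2d}J_x\le1$, and
$$K(E)^2+K(E)J_x\le C|x|^{-\alpha}J_x .\tag{13}$$
By (12) and Proposition 9(ii), applied with radius $r/2$,
$$|\langle F;H_x\rangle^{-E}|\le Cr^{-\alpha}J_x .\tag{14}$$

We may assume $\langle F\rangle=\langle H\rangle=0$. The measure $\langle\cdot\rangle^{-E}$ is $\langle\cdot\rangle$ tilted by $e^{-\mathcal V}$, where $\mathcal V=\sum_{uv\in E}K_{uv}\sigma_u\sigma_v$. Since $|\mathcal V|\le K(E)$, a Taylor expansion gives
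$$\langle F;H_x\rangle^{-E}=\langle F;H_x\rangle-\langle FH_x;\mathcal V\rangle+O(K(E)^2).\tag{15}$$

For $u,v\in\Lambda_r$, apply (12) and part (a) to the pairs $(F\sigma_u,\,H_x\sigma_{x+v})$ and $(F,H_x)$. The supports have bounded size and are at distance at least $\|x\|/2$. Thus, uniformly in $u$ and $v$,
$$\langle FH_x;\sigma_u\sigma_{x+v}\rangle=\langle F;\sigma_u\rangle\langle H;\sigma_v\rangle+O(J_x).$$
Combining this with (13)–(15),
$$\langle F;H_x\rangle=\beta\sum_{u,v\in\Lambda_r}\langle F;\sigma_u\rangle\,J_{x+v-u}\,\langle H;\sigma_v\rangle+O(r^{-\alpha}J_x).$$

The ratios $J_{x+v-u}/J_x$ are uniformly bounded by (J), and tend to $1$ for fixed $u,v$. Dominated convergence proves the asymptotic formula.

For $J_x=\mathbf C|x|^{-d-\alpha}$, the ratios are $1+O(r/|x|)$. Restricting the sums defining $\chi_F$ and $\chi_H$ to $\Lambda_r$ costs $O(r^{-\alpha})$. This gives the stated rate. ∎

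## 6. Proof of Theorem 2

Put $C_F(z)=\langle F;F_z\rangle$. This function is even, and Theorem 1 gives
$$C_F(z)=\big(\beta\chi_F^2A(z/|z|)+o(1)\big)|z|^{-d-\alpha}.\tag{16}$$
Since $p<\alpha$, the sum defining $R_L^F$ converges absolutely. Let
$$c_p(t)=\cos t-\sum_{j=0}^{p/2}\frac{(-1)^jt^{2j}}{(2j)!},\qquad\Psi_L(k)=\sum_zC_F(z)\,c_p(k\cdot z/L).$$
Insert $g(y)=\int\hat g(k)e^{ik\cdot y}\,dk/(2\pi)^d$ into $R_L^F$. The terms odd in $y-x$ cancel, leaving
$$R^F_L(f,g)=\int\Big(L^{-d}\sum_xf(x/L)e^{ik\cdot x/L}\Big)\hat g(k)\,\Psi_L(k)\,\frac{dk}{(2\pi)^d}.$$
The expression in brackets is uniformly bounded and converges to $\overline{\hat f(k)}$.

We have $|c_p(t)|\le C\min(|t|^p,|t|^{p+2})$. With (16), this gives $N_L|\Psi_L(k)|\le C(1+|k|)^{p+2}$ for $L\ge2$. As $\hat g$ decays rapidly, it suffices to show, for fixed $k$, that
$$N_L\Psi_L(k)\to\beta\chi_F^2\kappa_\alpha\psi(k).$$

**Case $p<\alpha<p+2$.** The regions $|z|<\varepsilon L$ and $|z|>L/\varepsilon$ contribute $O(\varepsilon^{p+2-\alpha})$ and $O(\varepsilon^{\alpha-p})$ to $L^\alpha\Psi_L(k)$. By (16), the rest is a Riemann sum up to $o(1)$. Hence
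$$L^\alpha\Psi_L(k)\to\beta\chi_F^2\int_{\mathbb R^d}c_p(k\cdot z)\frac{A(z/|z|)}{|z|^{d+\alpha}}\,dz=\beta\chi_F^2\,\psi(k)\int_0^\infty\frac{c_p(t)}{t^{1+\alpha}}\,dt .$$
The last integral equals $\kappa_\alpha$. This is classical for $p=0$. The general case follows by integration by parts, using $c_p''=-c_{p-2}$.

**Case $\alpha=p+2$.** The region $|z|>L$ contributes $O(1)$ to $L^\alpha\Psi_L(k)$. For $|z|\le L$, write $c_p(t)=\kappa_\alpha t^\alpha+O(|t|^{\alpha+2})$. The remainder also contributes $O(1)$. By (16),
$$L^\alpha\Psi_L(k)=\kappa_\alpha\sum_{|z|\le L}(k\cdot z)^\alpha C_F(z)+O(1)=\big(\beta\chi_F^2\kappa_\alpha\psi(k)+o(1)\big)\log L .$$
This completes the proof. ∎
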